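\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\bk}{{\mathbf k}}
\newcommand{\mF}{\mathbb F}
\newcommand{\mR}{\mathbb R}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\prk}{prk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Brk}{Brk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\vol}{vol}

\title{The exponent for rank in algebraic closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

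\begin{document}

\begin{abstract}
Let $Q$ be a form of degree $d\ge3$ over an arbitrary field $\bk$ of characteristic $p>d$. We study the optimal exponent $B$ in the inequality $\rk_\bk(Q)\le A\rk_{\bar\bk}(Q)^B$ between its Schmidt ranks over $\bk$ and over the algebraic closure. The best exponent known for all fields was $d-1$. We show that the optimal exponent is less than $\log_2d$, that it tends to $1$ as $p$ grows, and that it equals $\log p/\log(J_dp)+O_d(1/(p\log p))$ for an explicit constant $J_d<1$. For cubic forms we determine it exactly: it is $\log p/\log\Gamma_p$, where $\Gamma_p$ is the Ellenberg--Gijswijt constant of the cap set problem. In large characteristic we also obtain a nearly optimal bound for collections of forms.
\end{abstract}

\maketitle

\section{Introduction}

The following measure of complexity goes back to Schmidt \cite{Sch}.

\begin{definition}
For a form $Q$ of degree $d>1$ over a field $\bk$, the \emph{Schmidt rank} $\rk_\bk(Q)$ is the least number of reducible forms over $\bk$ whose sum is $Q$. For forms $Q_1,\ldots,Q_n$ of degree $d$, we write $\rk_\bk(Q_1,\ldots,Q_n)$ for the least rank of a non-trivial $\bk$-linear combination.
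\end{definition}

Assume that the characteristic is zero or larger than $d$. Lampert and Ziegler \cite{LZ} proved that
\[
\rk_\bk(Q)\le A[\rk_{\bar\bk}(Q)+1]^B
\]
for finite and global fields, with $B=2d$ for the latter. Adiprasito, Kazhdan and Ziegler \cite{AKZ} conjectured that $B=1$ works for every field, with $A=A(d)$. Baily and Lampert \cite{BL} obtained $B=1$ for many fields, with a constant depending on the transcendence degree, and Chen and Ye proved the conjecture for infinite perfect fields \cite{CY2} and for finite fields \cite{CY3}. For arbitrary fields, the best exponent is $B=d-1$, due to Bik, Draisma, Lampert and Ziegler \cite{BDLZ}.

Our aim is to find the correct exponent when nothing is assumed about the field. Fields of characteristic zero are perfect and quadratic forms are elementary, so we take $p>d\ge3$.

\begin{definition}
Let $B(p,d)$ be the infimum of those $B$ for which there is a constant $A$ such that $\rk_\bk(Q)\le A\rk_{\bar\bk}(Q)^B$ for every field $\bk$ of characteristic $p$ and every form $Q$ of degree $d$ over $\bk$.
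\end{definition}

The answer involves the constants from the solution of the cap set problem \cite{EG} and its analogue for $d$ summands:
\[
\Gamma_q=\Gamma_{q,d}=\min_{0<y<1}\frac{1+y+\cdots+y^{q-1}}{y^{(q-1)/d}},
\qquad
J_d=\min_{\lambda>0}\ e^{\lambda/d}\,\frac{1-e^{-\lambda}}{\lambda}.
\]
They satisfy (see section \ref{sec:reduction})
\begin{equation}\label{eq:constants}
2/d\le J_d<1,\qquad 1<\Gamma_q<q,\qquad J_dq\le\Gamma_q\le J_dq+O_d(1).
\end{equation}

\begin{theorem}[The exponent for arbitrary fields]\label{main}
For $p>d\ge3$ we have
\[
\frac{\log p}{\log\Gamma_{p,d}}\ \le\ B(p,d)\ \le\ \frac{\log p}{\log(J_dp)}.
\]
For $d=3$ the first inequality is an equality. It is an equality for every $d$ if $\bar\bk$ is replaced by $\bk^{1/p}$ in the definition of $B(p,d)$.
\end{theorem}

By \eqref{eq:constants}, this gives $B(p,d)<\log_2d$ for all $p>d$, and the two bounds differ by $O_d(1/(p\log p))$. In particular
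\[
B(p,d)=1+\frac{\log(1/J_d)+o(1)}{\log p}\qquad(p\to\infty).
\]
In characteristic $5$, for example, the exponent $2$ of \cite{BDLZ} for cubics is replaced by $B(5,3)=1.076\ldots$, and the exponent $3$ for quartics by a number between $1.19$ and $1.35$.

The substance of the theorem lies in the upper bounds. The lower bound comes from applying the usual cap set count to multiplication in a purely inseparable extension, and it shows that the linear conjecture cannot hold for all fields.\footnote{A linear bound for trilinear forms over every field is stated in \cite[Theorem 4.5]{Ch}. This is incompatible with proposition \ref{example}. The argument there uses the assertion that any lift to characteristic zero raises the geometric rank by at most one, which fails for lifts $pT$ of the zero tensor.}

At the price of a slightly larger exponent, the constant can be made independent of $p$. We can also treat several forms.

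\begin{theorem}[Uniform bounds and collections]\label{main-multiple}
Let $d\ge3$ and let $\bk$ be any field of characteristic $p$.
\begin{enumerate}
\item If $p\ge d^2$, then every form $Q$ of degree $d$ satisfies
\[
\rk_\bk(Q)\le A(d)\rk_{\bar\bk}(Q)^{1+2\log d/\log p}.
\]
\item If $\eps>0$ and $p\ge p_0(d,\eps)$, then any forms $Q_1,\ldots,Q_n$ of degree $d$ satisfy
\[
\rk_\bk(Q_1,\ldots,Q_n)\le A(d,\eps)\,[n\cdot\rk_{\bar\bk}(Q_1,\ldots,Q_n)]^{1+\eps}.
\]
\end{enumerate}
\end{theorem}

Writing $r$ for the rank over $\bar\bk$, the bound in \cite{BDLZ} for collections over infinite fields is $O_d(n^3r^{d-1})$. No bound of smaller order than $nr$ is possible. Indeed, if $L/\bk$ is separable of degree $n$, then every nonzero form $\operatorname{Tr}_{L/\bk}(c(x_1^d+\cdots+x_r^d))$, $c\in L$, is nonsingular in $nr$ variables and so has rank at least $nr/2$, while some non-trivial $\bar\bk$-combination has rank at most $r$.

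For $d\ge4$ we have not closed the gap in theorem \ref{main}. We expect the lower bound to be the truth.

\begin{conjecture}
$B(p,d)=\log p/\log\Gamma_{p,d}$ for all $p>d\ge3$.
\end{conjecture}

The main new ingredient is lemma \ref{generic}. It shows that for a form of rank $h$, a generic extension of $\bk$ lowers the degree of imperfection to $\log_ph+O(1)$ and changes the rank by at most a constant factor. A loss which is exponential in the degree of imperfection then becomes a small power of $h$. The lemma is in the spirit of incompressibility results for quasilinear hypersurfaces, see \cite{Scu}. To descend along a finite extension we restrict its multiplication tensor to a diagonal, an idea of Chen and Ye \cite{CY1}. The sharp constants come from the sum-free sets of Lov\'asz and Sauermann \cite{LS}.

Section \ref{sec:applications} records consequences for Birch rank and border rank. Section \ref{sec:reduction} passes to multilinear forms and proves the lower bound. The upper bounds are proved in section \ref{sec:general} for general degree, in section \ref{sec:cubic} for cubics, and in section \ref{sec:collections} for collections.

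\section{Applications}\label{sec:applications}

Two other geometric notions of rank are often used in place of $\rk_{\bar\bk}$.

\begin{definition}
The \emph{Birch rank} $\Brk(Q)$ is the codimension of the variety $\nabla Q=0$. The \emph{border rank} $\underline{\rk}(Q)$ is the least $r$ such that $Q$ lies in the Zariski closure of the forms of rank at most $r$ over $\bar\bk$.
\end{definition}

\begin{corollary}
Let $p>d\ge3$ and $B>B(p,d)$. There is a constant $A=A(p,d,B)$ such that, over every field of characteristic $p$, all forms of degree $d$ satisfy
\[
\rk_\bk(Q)\le A\Brk(Q)^B\qquad\text{and}\qquad\rk_\bk(Q)\le A\,\underline{\rk}(Q)^B.
\]
Both statements fail for $B<B(p,d)$.
\end{corollary}

\begin{proof}
A sum of $r$ products is singular wherever all $2r$ factors vanish, and $\Brk\le2r$ is a closed condition. Hence $\Brk(Q)\le2\,\underline{\rk}(Q)\le2\rk_{\bar\bk}(Q)$. Kazhdan, Lampert and Polishchuk \cite{KLP} proved that $\rk_{\bar\bk}(Q)\le(d-1)\Brk(Q)$ when $p\nmid d$. So the three quantities agree up to factors depending on $d$.
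\end{proof}

\section{Reduction to multilinear forms and separable points}\label{sec:reduction}

Throughout, $d\ge3$. Constants implied by $\ll$ and $O$ may depend on $d$ and on any subscripts, but on nothing else.

\begin{definition}
Let $P:V_1\times\cdots\times V_d\to\bk$ be a multilinear form. Its \emph{partition rank} $\prk_\bk(P)$ is the least number of terms in an expression of $P$ as a sum of products of two multilinear forms in complementary nonempty sets of the arguments. Put
\[
Z_P=\{(x_1,\ldots,x_{d-1}):P(x_1,\ldots,x_{d-1},\cdot)=0\}\subset V_1\times\cdots\times V_{d-1}=\mathbb A^N.
\]
The \emph{geometric rank} $\gr(P)$ is the codimension of $Z_P$. For infinite $\bk$, let $g_\bk(P)$ be the codimension of the Zariski closure of $Z_P(\bk)$.
\end{definition}

Since $Z_P$ is a cone, $\gr(P)\le r$ is a closed condition on $P$. We will use the following known results.

\begin{theorem}\label{known}
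If $\bk$ is infinite then $\prk_\bk(P)\ll g_\bk(P)$. If $\bk$ is finite then $\prk_\bk(P)\ll\gr(P)$.
\end{theorem}

The first statement is from \cite{KLP}; see also \cite[Theorem 5.2]{LZ}. For the second, partition rank is $\ll$ analytic rank by \cite[Theorem 1.1]{CY3}, and analytic rank is $\ll$ geometric rank \cite{BL,MZ}. The opposite inequality is elementary.

\begin{claim}\label{fibers}
Let $\bk$ be infinite. Then $\gr(P)\le g_\bk(P)\le\prk_\bk(P)$. If $d=3$ and the bilinear form $P(x,\cdot,\cdot)$ has rank at most $\rho$ for all $x$ in a subspace $U\subset V_1$, then $g_\bk(P)\le\codim U+\rho$.
\end{claim}

\begin{proof}
Suppose that $S\subset\bk^a\times\bk^b$ projects onto $S'\subset\bk^a$, with fibers which are linear subspaces of codimension at most $\rho$. The fibers of $\bar S$ have codimension at most $\rho$ over a dense constructible subset of $\bar S'$, so $\codim\bar S\le\codim\bar S'+\rho$. This gives the last statement. Now write $P=\sum_{i=1}^rR_iS_i$, where no $R_i$ involves $x_d$. Then $Z_P$ contains the common zeros of the $R_i$. Choose $x_1,\ldots,x_{d-1}$ in turn, regarding each $R_i$ as a linear condition on its last argument. The same observation gives $g_\bk(P)\le r$.
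\end{proof}

Here are the multilinear versions of our results. Write $\theta=\log p/\log\Gamma_{p,d}$, and put $P_c=\sum c_iP_i$ for a collection $P_1,\ldots,P_n$ of $d$-linear forms.

\begin{theorem}\label{main-ml}
Let $P$ be a $d$-linear form over any field $\bk$ of characteristic $p>0$, and let $\eps>0$.
\begin{enumerate}
\item If $p\ge d^2$, then $\prk_\bk(P)\ll\gr(P)^{1+2\log d/\log p}$.
\item If $p>d$, then $\prk_\bk(P)\ll_{p,\eps}\gr(P)^{\log p/\log(J_dp)+\eps}$.
\item For every $p$ we have $\prk_\bk(P)\ll_{p,\eps}\prk_{\bk^{1/p}}(P)^{\theta+\eps}$.
\item If $d=3$, then for every $p$ we have $\prk_\bk(P)\ll_{p,\eps}\gr(P)^{\theta+\eps}$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{combination}
Let $P_1,\ldots,P_n$ be $d$-linear forms over a field $\bk$ of characteristic $p$, and suppose that $\prk_{\bar\bk}(P_c)\le r$ for some nonzero $c\in\bar\bk^n$. For each $0<\sigma<1$ there is a nonzero $c'\in\bk^n$ with
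\[
\gr(P_{c'})\ll_\sigma n^Er,\qquad E=\frac1\sigma\Big(1+2\log_p\frac{d-1}{1-\sigma}\Big).
\]
\end{proposition}

The exponent $\theta$ cannot be lowered. The count in the next proof is that of \cite{EG}; compare \cite{BCC}.

\begin{proposition}\label{example}
Let $\bk=\mF_p(t_1,t_2,\ldots)$. For every $m$ there is a symmetric $d$-linear form $P$ with $\prk_\bk(P)\ge p^m$ and $\prk_{\bk^{1/p}}(P)\le d\,\Gamma_p^m$.
\end{proposition}

\begin{proof}
Let $L=\bk(t_1^{1/p},\ldots,t_m^{1/p})$, let $\lambda:L\to\bk$ be a nonzero linear map, and put $P=\lambda(x_1\cdots x_d)$ on $L^d$. As $L$ is a field, a rational point of $Z_P$ has $x_i=0$ for some $i$. Thus $g_\bk(P)=p^m$.

Over $\bk^{1/p}$ the algebra $L$ becomes $\bk^{1/p}[\tau_1,\ldots,\tau_m]/(\tau_1^p,\ldots,\tau_m^p)$. A nonzero product of $d$ monomials has a factor of degree at most $(p-1)m/d$. For each $0<y<1$, the number of such monomials is at most $y^{-(p-1)m/d}(1+\cdots+y^{p-1})^m$. Grouping the terms of $P$ according to this factor and its position gives the second inequality.
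\end{proof}

\begin{proof}[Proof of theorems \ref{main} and \ref{main-multiple} assuming theorem \ref{main-ml} and proposition \ref{combination}]
For $p>d$, forms $Q$ of degree $d$ correspond to symmetric $d$-linear forms $\tilde Q$, and
\[
\rk_K(Q)\le\prk_K(\tilde Q)\le\tbinom d{\lfloor d/2\rfloor}\rk_K(Q)
\]
over every extension $K$ of $\bk$ \cite[Claim 3.2]{LZ}. Also $\gr\le\prk_{\bar\bk}$. So theorem \ref{main} follows from proposition \ref{example} and parts (2)--(4) of theorem \ref{main-ml}, and theorem \ref{main-multiple}(1) follows from part (1). For theorem \ref{main-multiple}(2), apply part (1) to the form $P_{c'}$ of proposition \ref{combination}, taking $\sigma$ close to $1$ and then $p$ large.

We also verify \eqref{eq:constants}. Put $\phi(\lambda)=\int_0^1e^{\lambda(1/d-v)}\,dv$. Then $J_d=\min\phi$, and the substitution $y=e^{-\lambda/q}$ gives $\Gamma_q=q\min\phi(\lambda)/\phi(\lambda/q)$. Since $\phi(0)=1$ and $\phi'(0)<0$, we have $J_d<1$ and $\Gamma_q<q$; clearly $\Gamma_q>1$. Jensen's inequality on $[0,2/d]$ gives $\phi\ge2/d$. H\"older's inequality gives $\phi(\lambda/q)\le\phi(\lambda)^{1/q}$, whence $\Gamma_q\ge J_dq$. Evaluating at the minimum point of $\phi$ gives $\Gamma_q\le J_dq+O(1)$.
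\end{proof}

\subsection{Finite extensions}
We need the following theorem, due to Kleinberg, Sawin and Speyer when $d=3$.

\begin{theorem}[Theorem 1.3 in \cite{LS}]\label{sumfree}
Fix $q\ge2$. For every $m$ there are $M\ge\Gamma_q^{\,m-O_q(\sqrt m)}$ and elements $b_{ij}\in(\mZ/q)^m$, $i\in[d]$, $j\in[M]$, such that $b_{1j_1}+\cdots+b_{dj_d}=0$ if and only if $j_1=\cdots=j_d$.
\end{theorem}

\begin{lemma}\label{finite}
Let $\bk$ be infinite and let $L=\bk(\alpha_1,\ldots,\alpha_m)$ be a finite extension.
\begin{enumerate}
\item We have $g_\bk(P)\le(d-1)^m\prk_L(P)$.
\item If $\alpha_i^q\in\bk$ for all $i$ and $[L:\bk]=q^m$, then $g_\bk(P)\le(q/\Gamma_q)^me^{O_q(\sqrt m)}\prk_L(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda:L\to\bk$ be a nonzero linear map. Regard $\lambda\circ P$ as a $\bk$-multilinear form on the spaces $V_i\otimes L$. The bilinear form $\lambda(yz)$ has rank $[L:\bk]$, so
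\begin{equation}\label{eq:weil}
\prk_\bk(\lambda\circ P)\le[L:\bk]\prk_L(P).
\end{equation}
Suppose that $a_{ij}\in L$, $i\in[d]$, $j\in[M]$, are such that $\lambda(a_{1j_1}\cdots a_{dj_d})\ne0$ exactly when $j_1=\cdots=j_d$. Substituting $x_i=\sum_ja_{ij}x_{ij}$ turns $\lambda\circ P$ into a direct sum of $M$ nonzero multiples of $P$. The variety $Z$ of this sum is $Z_P^M$, so claim \ref{fibers} gives
\[
Mg_\bk(P)\le[L:\bk]\prk_L(P).
\]

For (2), let $\lambda$ be the coefficient of $1$ in the monomial basis, and take $a_{ij}=\alpha^{b_{ij}}$ with $b_{ij}$ from theorem \ref{sumfree}.

For (1), let $N_l$ be the degree of $\alpha_l$ over $\bk(\alpha_1,\ldots,\alpha_{l-1})$. Each element of $L$ is $f(\alpha)$ for a unique polynomial $f$ of degree less than $N_l$ in the $l$-th variable. Choose a grid in $\bk^m$ with sides of size $\lceil N_l/(d-1)\rceil$, and let $f_j$ be its Lagrange polynomials, indexed by the grid points $j$. Put $a_{ij}=f_j(\alpha)$ for $i<d$, and choose $a_{dj}$ so that $\lambda(a_{dj}f(\alpha))=f(j)$ for all $f$ as above. A product of $d-1$ Lagrange polynomials is such an $f$, so these elements have the required property.
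\end{proof}

\subsection{Separable points}
Separable extensions below need not be algebraic. The \emph{degree of imperfection} of $\bk$ is the size of a $p$-basis. Recall MacLane's criterion: $K/\bk$ is separable if and only if a $p$-basis of $\bk$ remains $p$-independent in $K$.

\begin{definition}
Let $h_\bk(P)$ be the minimum of $N-\trdeg_\bk\bk(x)$ over all points $x$ of $Z_P$ with coordinates in a separable extension of $\bk$. Equivalently, it is the least codimension in $\mathbb A^N$ of a geometrically reduced $\bk$-subvariety of $Z_P$.
\end{definition}

\begin{lemma}\label{sep}
For every field $\bk$ we have $h_\bk(P)\le\prk_\bk(P)\ll h_\bk(P)$. For an extension $K/\bk$ we have $h_K(P)\le h_\bk(P)$, with equality if it is separable. If $\bk$ has degree of imperfection $m$, then
\begin{equation}\label{eq:crude}
h_\bk(P)\ll(d-1)^m\gr(P).
\end{equation}
\end{lemma}

\begin{proof}
A geometrically reduced variety remains so after base change, so $h_K\le h_\bk$. If $K/\bk$ is separable, a point $x$ separable over $K$ is separable over $\bk$, and $\trdeg_\bk\bk(x)\ge\trdeg_KK(x)$. This gives equality. Over a perfect field $h=\gr$, so finite fields are covered by theorem \ref{known}.

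Let $\bk$ be infinite. The closure of a set of rational points is geometrically reduced, so $h_\bk\le g_\bk\le\prk_\bk$. Points over $\bk^{\rm sep}$ are dense in any geometrically reduced variety, so $g_{\bk^{\rm sep}}\le h_\bk$. By theorem \ref{known}, $\prk_L\ll h_\bk$ for some finite separable extension $L$. It is simple, so lemma \ref{finite}(1) and theorem \ref{known} give $\prk_\bk\ll h_\bk$.

Finally, $P$ has partition rank $\ll\gr(P)$ over the perfect closure, hence over some $\bk^{1/q}$. This extension has $m$ generators, and lemma \ref{finite}(1) gives \eqref{eq:crude}.
\end{proof}

\section{Proof of results for arbitrary degree}\label{sec:general}

Geometrically, the next lemma replaces a base variety with function field $\bk$ by a generic subvariety of dimension $a$. The point is that an inseparable relation over the base would reveal the whole jet of a hypersurface containing this subvariety, and such a jet depends on very many parameters.

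\begin{lemma}[Generic extensions]\label{generic}
Let $\bk$ have finite degree of imperfection, let $q=p^e$ with $e\ge0$, and let $a\ge1$. There is an extension $F/\bk$ of degree of imperfection at most $a$ with the following property. If $x$ is a finite tuple in a separable extension of $F$ and
\[
\trdeg_\bk\bk(x)-\trdeg_FF(x)<(pq)^a-1,
\]
then $\bk^{1/q}(x)$ is separable over $\bk^{1/q}$.
\end{lemma}

\begin{proof}
Let $t=(t_1,\ldots,t_m)$ be a $p$-basis of $\bk$. If $m\le a$, take $F=\bk$. Otherwise put $t'=(t_1,\ldots,t_a)$ and $I=\{0,\ldots,pq-1\}^a\setminus\{0\}$. Take indeterminates $s_{i\beta}$ for $a<i\le m$ and $\beta\in I$, and set
\[
u_i=t_i-\sum_{\beta\in I}s_{i\beta}t'^\beta\quad(a<i\le m),\qquad F=\bk\big(s^{1/p^\infty},u^{1/p^\infty}\big).
\]
The field $\bk(s^{1/p^\infty})$ has $p$-basis $t$, hence also $p$-basis $(t',u)$. Therefore $t'$ is a $p$-basis of $F$.

Let $x$ lie in a separable extension $\Phi$ of $F$, and put $K=\bk(x)$. Suppose that $\bk^{1/q}(x)/\bk^{1/q}$ is inseparable. Raising to the power $q$, the same holds for $\bk(x^q)/\bk$. So $t$ is a zero of a nonzero polynomial with all partial degrees less than $p$ and with coefficients in $\bk^p(x^{pq})=K^{pq}[t_1^p,\ldots,t_m^p]$. If we choose this polynomial of least total degree, its gradient at $t$ is nonzero. Writing its coefficients as polynomials in the $t_i^p$, we obtain
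\[
f\in K^{pq}[X_1,\ldots,X_m],\qquad f(t)=0,\qquad\nabla f(t)\ne0.
\]

Since $t'$ is $p$-independent in $\Phi$, the field $\Phi^{pq}[t']$ has degree $(pq)^a$ over $\Phi^{pq}$. There is thus a homomorphism of $\Phi^{pq}$-algebras
\[
\Phi^{pq}[t']\longrightarrow\Phi[\tau_1,\ldots,\tau_a]/(\tau_1^{pq},\ldots,\tau_a^{pq}),\qquad t'\mapsto t'+\tau.
\]
It fixes all $s_{i\beta}$ and $u_i$. For $i>a$ it therefore sends $t_i$ to $t_i+y_i(\tau)$, where
\[
y_i(\tau)=\sum_{\beta\in I}s_{i\beta}\big((t'+\tau)^\beta-t'^\beta\big)=\sum_{\beta\in I}y_{i\beta}\tau^\beta.
\]
The $y_{i\beta}$ are obtained from the $s_{i\beta}$ by a unitriangular $\bk$-linear substitution. Applying the homomorphism to $f(t)=0$ gives
\begin{equation}\label{eq:jet}
f\big(t'+\tau,\ t_{a+1}+y_{a+1}(\tau),\ldots,t_m+y_m(\tau)\big)=0.
\end{equation}
If $\partial_if(t)$ vanished for all $i>a$, the linear terms of \eqref{eq:jet} would give $\nabla f(t)=0$. So we may assume that $\partial_mf(t)\ne0$.

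For $\beta\in I$, the coefficient of $\tau^\beta$ in \eqref{eq:jet} expresses $\partial_mf(t)y_{m\beta}$ as a polynomial over $K$ in the $y_{i\gamma}$ with $i<m$ and the $y_{m\gamma}$ with $|\gamma|<|\beta|$. By induction on $|\beta|$, the field $K(s)$ is generated over $K$ by the $y_{i\gamma}$ with $i<m$. As $F$ is algebraic over $\bk(s)$, we get
\[
(m-a)|I|+\trdeg_FF(x)=\trdeg_\bk K(s)\le\trdeg_\bk K+(m-a-1)|I|.
\]
Since $|I|=(pq)^a-1$, this contradicts the hypothesis.
\end{proof}

We use the lemma twice: to bound the number of generators of the relevant inseparable extension, and to bound its exponent.

\begin{proposition}\label{reduce}
Let $\bk$ have finite degree of imperfection and let $h=h_\bk(P)\ge1$.
\begin{enumerate}
\item There is an extension $F/\bk$ with $h_F(P)=h$ whose degree of imperfection $m$ satisfies $p^m\le p(h+1)$.
\item For $0<\eps<1$ there is a power $q=q(p,d,\eps)\ge p$ of $p$ with $\prk_{\bk^{1/q}}(P)\ll h^\eps\gr(P)$.
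\end{enumerate}
\end{proposition}

\begin{proof}
Given $q$, let $a$ be least with $(pq)^a>h+1$, and let $F$ be as in lemma \ref{generic}. Choose a point $x$ realizing $h_F(P)$. Then
\[
0\le\trdeg_\bk\bk(x)-\trdeg_FF(x)\le h_F(P)\le h<(pq)^a-1.
\]
So $x$ is separable over $\bk^{1/q}$, and $h_{\bk^{1/q}}(P)\le h_F(P)$. Taking $q=1$ proves (1). For (2), take $q$ with $(pq)^\eps\ge d-1$. By \eqref{eq:crude},
\[
h_F(P)\ll(d-1)^a\gr(P)\le(d-1)(h+1)^\eps\gr(P).\qedhere
\]
\end{proof}

\begin{proof}[Proof of theorem \ref{main-ml}(1)--(3)]
Assume $P\ne0$. We may replace $\bk$ by a finitely generated subfield over which $P$ is defined. In part (3) we also include the $p$-th powers of the coefficients of a shortest decomposition over $\bk^{1/p}$. Finite fields are covered by theorem \ref{known}, so let $\bk$ be infinite. By lemma \ref{sep} it suffices to bound $h=h_\bk(P)$. By proposition \ref{reduce}(1) we may extend $\bk$ and assume that its degree of imperfection satisfies
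\[
m\le1+\log_p(h+1).
\]

(1) Put $\delta=\log(d-1)/\log p\le1/2$. Inequality \eqref{eq:crude} gives $h\ll h^\delta\gr(P)$, and $1/(1-\delta)\le1+2\delta$.

(2) Take $q$ from proposition \ref{reduce}(2). The extension $\bk^{1/q}$ has degree $q^m$ and is generated by the $q$-th roots of a $p$-basis. By lemma \ref{finite}(2) and \eqref{eq:constants},
\[
h\le J_d^{-m}e^{O_q(\sqrt m)}\prk_{\bk^{1/q}}(P)\ll_{p,\eps}h^{\log(1/J_d)/\log p+2\eps}\gr(P).
\]
Now $1-\log(1/J_d)/\log p=\log(J_dp)/\log p>0$, and $\eps$ is arbitrary.

(3) Lemma \ref{finite}(2) with $q=p$ gives
\[
h\le(p/\Gamma_p)^me^{O_p(\sqrt m)}\prk_{\bk^{1/p}}(P)\ll_{p,\eps}h^{1-1/\theta+\eps}\prk_{\bk^{1/p}}(P).\qedhere
\]
\end{proof}

\section{Proof for cubic forms}\label{sec:cubic}

In this section $d=3$, so the partition rank is the least total codimension of subspaces $U_i\subset V_i$ with $P(U_1,U_2,U_3)=0$. We first degenerate $P$ to a form whose coefficients are monomials. For such forms, the contributions of the successive steps $\bk\subset\bk^{1/p}\subset\bk^{1/p^2}\subset\cdots$ can be bounded together.

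\subsection{Monomial forms}
Let $\kappa$ be algebraically closed of characteristic $p$. For a finitely generated group $\Delta\subset\mR$, let $\kappa(\Delta)$ be the field generated over $\kappa$ by the monomials $z^\gamma$, $\gamma\in\Delta$.

\begin{definition}
A trilinear form $M$ over $\kappa(\Delta)$ is \emph{monomial} if its coefficients are
\[
M_{abc}=\bar M_{abc}\,z^{w_1(a)+w_2(b)+w_3(c)},
\]
where $\bar M$ is a trilinear form over $\kappa$ and the weights $w_i$ are real. Given $\Delta'\supset\Delta$, a vector over $\kappa$ is \emph{$\Delta'$-homogeneous} if the weights on its support are congruent modulo $\Delta'$. A subspace spanned by such vectors is \emph{$\Delta'$-graded}.
\end{definition}

If $u$ is a $\Delta'$-homogeneous vector in the $i$-th space, with weights congruent to $w$, its \emph{lift} is the vector $(u_az^{w-w_i(a)})_a$ over $\kappa(\Delta')$.

\begin{claim}\label{graded}
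$\prk_{\kappa(\Delta')}(M)$ is the least total codimension of three $\Delta'$-graded subspaces on which $\bar M$ vanishes.
\end{claim}

\begin{proof}
Lifting homogeneous bases of such subspaces gives subspaces of the same dimensions on which $M$ vanishes. Conversely, suppose that $M(U_1,U_2,U_3)=0$. For nonzero $x\in U_i$, take the coefficient of the lowest power of $z$ in the expansion of $(x_az^{w_i(a)})_a$. These leading vectors are $\Delta'$-homogeneous and $\bar M$ vanishes on them. They span a space of dimension at least $\dim U_i$. To see this, pick $x$, pick an index $a$ in the support of its leading vector, and continue inductively in $U_i\cap\{x_a=0\}$.
\end{proof}

The next argument is a version, for real weights, of Langton's method of semistable reduction \cite{La}.

\begin{proposition}\label{degenerate}
Let $P\ne0$ be a trilinear form over an infinite finitely generated field $\bk$ of characteristic $p$. There is a monomial form $M$ over some $\kappa(\Delta)$, on spaces of the same dimensions, with $\gr(M)\le\gr(P)$ and $h_\bk(P)\le4\prk_{\kappa(\Delta)}(M)$.
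\end{proposition}

\begin{proof}
Let $t_1,\ldots,t_m$ be a separating transcendence basis of $\bk$ over $\mF_p$; it is a $p$-basis. Let $\kappa=\bar\bk$, and let $\Delta$ be generated by rationally independent positive numbers $\gamma_1,\ldots,\gamma_m$. Let $K=\kappa((z^\Delta))$ be the field of Hahn series, with $|z^\gamma|=e^{-\gamma}$. By Hensel's lemma, $t_i\mapsto t_i+z^{\gamma_i}$ extends to an embedding $\bk\to K$, through which we view $P$ over $K$. Since $\kappa\subset K^p$, any extension of $K$ in which the $z^{\gamma_i}$ are $p$-independent is separable over $\bk$.

The field $K$ is spherically complete, so any two ultrametric norms on a finite-dimensional $K$-space have a common orthogonal basis \cite[\S1]{BE}. We consider triples $\nu=(\nu_1,\nu_2,\nu_3)$ of norms on the spaces $V_i\otimes K$, and write $\|P\|_\nu$ for the operator norm. For $\nu\le\nu'$, let $\vol(\nu,\nu')$ be the sum of $\log(\nu_i'(v)/\nu_i(v))$ over common orthogonal bases of the three spaces. It depends only on the induced norms on the top exterior powers, so it is additive. Clearly $\nu'\le e^{\vol(\nu,\nu')}\nu$.

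\textbf{Improving a norm.} Given $\nu$, choose orthogonal bases, with norms $e^{-w_i(a)}$, and write $\|P\|_\nu=e^{-\mu}$. The coefficient $P_{abc}$ has order at least $w_1(a)+w_2(b)+w_3(c)+\mu$. The terms of exactly this order make up a monomial form $M$, with $\mu$ absorbed into $w_3$. Over $\kappa((z^\mR))$, the form $\bar M$ is the reduction of a rescaling of $P$. Hence $\gr(M)=\gr(\bar M)\le\gr(P)$. Let $R$ be the maximum of $\prk_{\kappa(\Delta)}(M)$ over all these choices. We will show that $h_\bk(P)\le4R$.

By claim \ref{graded}, $\bar M$ vanishes on $\Delta$-graded subspaces of total codimension at most $R$. Extend homogeneous bases of these subspaces to homogeneous bases of the whole spaces. Their lifts are again orthogonal bases. On a triple of lifts coming from the three subspaces, the norm $\|P\|_\nu$ is not attained. Multiply the norms of the remaining basis vectors by $e^\delta$. For all sufficiently small $\delta>0$, this gives $\nu'\ge\nu$ with
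\begin{equation}\label{eq:step}
\vol(\nu,\nu')\le R\delta,\qquad\|P\|_{\nu'}\le e^{-\delta}\|P\|_\nu.
\end{equation}

\textbf{Iterating.} Let $\nu^0$ be the triple of maximum norms in fixed coordinates, and let $T$ be a positive integer. Consider the pairs $(\nu,\ell)$ with
\[
\nu\ge\nu^0,\qquad0\le\ell\le T,\qquad\vol(\nu^0,\nu)\le R\ell,\qquad\|P\|_\nu\le e^{-\ell}\|P\|_{\nu^0},
\]
ordered componentwise. Along a chain the volumes increase and are bounded. Thus the logarithms of the norms converge uniformly, and the supremum is again such a pair. Zorn's lemma gives a maximal pair, and by \eqref{eq:step} it has $\ell=T$.

In common orthogonal bases for this $\nu$ and $\nu^0$, discard the vectors with $\nu_i(v)>e^{T/4}\nu_i^0(v)$. There are at most $4R$ of them. On the spans $U_i^T$ of the others, $P$ has $\nu^0$-norm at most $e^{-T/4}\|P\|_{\nu^0}$.

\textbf{Passing to the limit.} Choosing a minor of largest absolute value, give each $U_i^T$ a basis matrix which has entries of absolute value at most $1$ and contains an identity submatrix of full size. Fix a non-principal ultrafilter on the integers $T$. Let $K^*$ be the valued field of bounded sequences in $K$ modulo those tending to zero along the ultrafilter. The bases define subspaces over $K^*$, of total codimension at most $4R$, on which $P$ vanishes.

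The elements $z^{b\cdot\gamma}$, $b\in\{0,\ldots,p-1\}^m$, have distinct orders modulo $p\Delta$. Therefore $|\sum_bc_b^pz^{b\cdot\gamma}|=\max_b|c_b^pz^{b\cdot\gamma}|$ for $c_b\in K$, and by taking limits also for $c_b\in K^*$. So $K^*/\bk$ is separable, and $h_\bk(P)=h_{K^*}(P)\le4R$ by lemma \ref{sep}.
\end{proof}

\subsection{The bound for monomial forms}
We now separate the weights by random quotients. A similar device was used by Fox and Lov\'asz \cite{FL}.

\begin{proposition}\label{monomial}
If $M$ is monomial and its first space has dimension $n$, then
\[
\prk_{\kappa(\Delta)}(M)\ll_{p,\eps}n^{1-1/\theta+\eps}\gr(M).
\]
\end{proposition}

\begin{proof}
Put $\Delta_i=p^{-i}\Delta$, so that $\kappa(\Delta_i)=\kappa(\Delta)^{1/p^i}$. Since $M$ has partition rank at most $n$, proposition \ref{reduce}(2) gives an integer $l=l(p,\eps)\ge1$ with
\begin{equation}\label{eq:top}
\prk_{\kappa(\Delta_l)}(M)\ll n^\eps\gr(M).
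\end{equation}
Call a subset of $\mR/\Delta$ \emph{good} if there are groups $\Delta_{i-1}\subset\Delta_i'\subset\Delta_i$, $1\le i\le l$, such that $\prod_i[\Delta_i:\Delta_i']\le(4lp)^ln$ and any two of its elements which are congruent modulo $\Delta_i'$ are congruent modulo $\Delta_{i-1}$.

We claim that every set $S\subset\mR/\Delta$ with $1\le|S|\le n$ has a good subset of size at least $|S|/(2(1+\log_2n)^l)$. By the pigeonhole principle there are powers of two $1=N_0\le\cdots\le N_l\le n$ and a subset $S_1$ of size at least $|S|/(1+\log_2n)^l$ such that
\[
N_i\le|S\cap(w+\Delta_i)|<2N_i\qquad(w\in S_1,\ 0\le i\le l).
\]
Inside each coset of $\Delta_i$, the set $S_1$ meets at most $2N_i/N_{i-1}$ cosets of $\Delta_{i-1}$. Let $p^{m_i}$ be the least power of $p$ which is at least $4lN_i/N_{i-1}$. Let $\Delta_i'/\Delta_{i-1}$ be the kernel of a uniformly random linear map $\Delta_i/\Delta_{i-1}\to\mF_p^{m_i}$. The product of the indices is at most $(4lp)^ln$. For given $w\in S_1$ and $i$, the probability that $w-w'\in\Delta_i'\setminus\Delta_{i-1}$ for some $w'\in S_1$ is at most $1/(2l)$. For some choice of the maps, at least half of the elements of $S_1$ avoid all these events. They form the required good subset.

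Applying the claim repeatedly, we partition the set of classes of the weights $w_1(a)$ into $O_l((\log2n)^{l+1})$ good sets. Accordingly $M$ is a sum of that many restrictions $M'$, each of which satisfies \eqref{eq:top} with $M'$ on the left.

Fix one such $M'$, with its groups $\Delta_i'$. Let $U_1,U_2,U_3$ be $\Delta_i'$-graded subspaces realizing $\prk_{\kappa(\Delta_i')}(M')$. By goodness, $U_1$ is $\Delta_{i-1}$-graded, so its lift is defined over $\kappa(\Delta_{i-1})$. For $x$ in this lift, $M'(x,\cdot,\cdot)$ has rank at most $\codim U_2+\codim U_3$. Claim \ref{fibers} and theorem \ref{known} give
\[
\prk_{\kappa(\Delta_{i-1})}(M')\ll\prk_{\kappa(\Delta_i')}(M').
\]
Lemma \ref{finite}(2) with $q=p$, together with theorem \ref{known}, gives
\[
\prk_{\kappa(\Delta_i')}(M')\ll_{p,\eps}[\Delta_i:\Delta_i']^{1-1/\theta+\eps}\prk_{\kappa(\Delta_i)}(M').
\]
Combining these for $i=1,\ldots,l$ with \eqref{eq:top}, we get $\prk_{\kappa(\Delta)}(M')\ll_{p,\eps}n^{1-1/\theta+2\eps}\gr(M)$. Sum over the forms $M'$ and rename $\eps$.
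\end{proof}

\begin{proof}[Proof of theorem \ref{main-ml}(4)]
As before, assume that $\bk$ is infinite and finitely generated, and that $h=h_\bk(P)\ge1$. Write $s_i=\dim V_i$. Let $\Lambda$ be an $s_1\times h$ matrix of indeterminates, let $\bk'=\bk(\Lambda)$, and put $P'(y,x_2,x_3)=P(\Lambda y,x_2,x_3)$. Then $\gr(P')\le\prk_{\bar\bk}(P)\ll\gr(P)$.

We check that $h_{\bk'}(P')\ge h$. Let $(y,x_2)\in Z_{P'}$ be separable over $\bk'$, of transcendence degree $D$. We need $D\le s_2$, which is clear if $y=0$. Otherwise $\bk'(y,x_2)$ is generated over $\bk(\Lambda y,x_2)$ by $y$ and $h-1$ columns of $\Lambda$. As $(\Lambda y,x_2)\in Z_P$ is separable over $\bk$, we get
\[
hs_1+D\le(s_1+s_2-h)+h+(h-1)s_1,
\]
that is, $D\le s_2$.

Propositions \ref{degenerate} and \ref{monomial}, applied to $P'$, now give $h\ll_{p,\eps}h^{1-1/\theta+\eps}\gr(P)$. Lemma \ref{sep} completes the proof.
\end{proof}

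\section{Proof for collections of forms}\label{sec:collections}

It remains to prove proposition \ref{combination}. We descend a whole space of combinations at a time, so that the factor $n$ is paid only once.

\begin{lemma}\label{subspace}
Let $\bk$ be infinite, let $L=\bk(\alpha_1,\ldots,\alpha_m)$ have finite degree $D$, let $\lambda:L\to\bk$ be a nonzero linear map, and let $0<\sigma<1$. Suppose that $W\subset L^n$ is a nonzero subspace with $\prk_{\bar\bk}(\lambda\circ P_c)\le D\rho$ for all $c\in W$. Then there are a nonzero subspace $W'\subset\bk^n$ and a number $\rho'$ such that $\gr(P_{c'})\le\rho'$ for all $c'\in W'$ and
\[
\frac{\rho'^\sigma}{\dim_\bk W'}\le\Big(\frac{d-1}{1-\sigma}\Big)^m\frac{\rho^\sigma}{\dim_LW}.
\]
\end{lemma}

\begin{proof}
Let $N_l$ be as in the proof of lemma \ref{finite}, so that the $\alpha^b$ with $0\le b_l<N_l$ form a basis of $L$. Order exponents lexicographically, with the last coordinate most significant. Then every monomial $\alpha^\beta$ is a combination of basis monomials which do not come after $\beta$. Let $W_b\subset\bk^n$ consist of the vectors $\lambda(\alpha^bc)$, where $c\in W$ satisfies $\lambda(\alpha^\beta c)=0$ for all $\beta$ preceding $b$. These are the successive quotients of a filtration of $W$, so $\sum_b\dim_\bk W_b=D\dim_LW$.

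Take $c'=\lambda(\alpha^bc)\in W_b$. In $\lambda\circ P_c$ substitute $x_i=\sum_\beta\alpha^\beta\xi^{\omega\cdot\beta}x_{i\beta}$, where coordinatewise $0\le\beta\le b/(d-1)$ for $i<d$ and $0\le\beta\le b$ for $i=d$. Here $\xi$ is a scalar and $\omega$ is an integer vector inducing the lexicographic order on the finitely many exponents involved. Divide by $\xi^{\omega\cdot b}$ and let $\xi\to0$. The limit
\[
\sum_{\beta_1+\cdots+\beta_d=b}P_{c'}(x_{1\beta_1},\ldots,x_{d\beta_d})
\]
has geometric rank at most $D\rho$. Its variety $Z$ is defined by the polynomial identity $P_{c'}(x_1(X),\ldots,x_{d-1}(X),\cdot)=0$, where $x_i(X)=\sum_\beta x_{i\beta}X^\beta$. Evaluating on a grid shows that its codimension is at least $\gr(P_{c'})\prod_l(\lfloor b_l/(d-1)\rfloor+1)$. Thus
\[
\gr(P_{c'})\le\rho_b:=(d-1)^m\rho\prod_l\frac{N_l}{b_l+1}.
\]
Since $\sum_{j=1}^{N_l}(N_l/j)^\sigma\le N_l/(1-\sigma)$, we have $\sum_b\rho_b^\sigma\le D\rho^\sigma((d-1)/(1-\sigma))^m$. Hence some pair $(W_b,\rho_b)$ with $W_b\ne0$ is as required.
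\end{proof}

\begin{proof}[Proof of proposition \ref{combination}]
By the Nullstellensatz we may assume that $\bk$ is finitely generated. If $\bk$ is finite, we use Polishchuk's argument from \cite[\S3]{LZ}. The span of the Galois conjugates of $c$ is defined over $\bk$ and is spanned by at most $n$ of them, so it contains a nonzero $c'\in\bk^n$ with $\prk_{\bar\bk}(P_{c'})\le nr$.

Suppose that $\bk$ is infinite. Let $a$ be least with $p^a>n^2+1$, and take $F$ from lemma \ref{generic} with $q=1$. The vector $c$ and a decomposition of $P_c$ are defined over a finite extension of $F$ with at most $a+1$ generators, namely one separable element and roots of a $p$-basis. By \eqref{eq:weil}, lemma \ref{subspace} applies over $F$ to the line through $c$. It gives a subspace $W_1\subset F^n$ and a bound $\rho_1$.

Let $x$ be a basis matrix of $W_1$. It has at most $n^2<p^a-1$ entries, so $\bk(x)/\bk$ is separable by lemma \ref{generic}. Points over $\bk^{\rm sep}$ are therefore dense in the $\bk$-closure of $x$. Linear independence is an open condition, and having geometric rank at most $\rho_1$ on the whole span is a closed condition. So there is a subspace $W_2$ over a finite separable extension $L/\bk$, of the same dimension as $W_1$, on which the geometric rank is at most $\rho_1$.

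For $v\in W_2$, the form $\lambda\circ P_v$ splits over $\bar\bk$ as a direct sum of multiples of the $[L:\bk]$ conjugates of $P_v$. Its partition rank over $\bar\bk$ is thus $\ll[L:\bk]\rho_1$. Apply lemma \ref{subspace} again, now with $m=1$. The resulting subspace has dimension at most $n$, so we obtain a nonzero $c'\in\bk^n$ with
\[
\gr(P_{c'})^\sigma\ll n\Big(\frac{d-1}{1-\sigma}\Big)^{a+2}r^\sigma.
\]
As $a\le2+2\log_pn$, the proposition follows.
\end{proof}

\end{document}
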